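\documentclass[a4paper, 11pt]{amsart}
\usepackage{amssymb}
\usepackage[all]{xy}

\numberwithin{equation}{subsection}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\sHom}{\mathcal{H}om}
\newcommand{\per}{\operatorname{per}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ten}{\otimes}
\newcommand{\iso}{\stackrel{\sim}{\to}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ca}{{\mathcal A}}
\newcommand{\cb}{{\mathcal B}}
\newcommand{\cd}{{\mathcal D}}
\newcommand{\ch}{{\mathcal H}}
\newcommand{\ci}{{\mathcal I}}
\newcommand{\ck}{{\mathcal K}}
\newcommand{\co}{{\mathcal O}}
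\newcommand{\cs}{{\mathcal S}}
\newcommand{\ct}{{\mathcal T}}
\newcommand{\cy}{{\mathcal Y}}
\renewcommand{\tilde}[1]{\widetilde{#1}}
\renewcommand{\hat}[1]{\widehat{#1}}

\begin{document}
\title[Geometric realizations via orbifolds]{Geometric realizations of
coherent dg algebras\\ via orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in characteristic zero, the perfect derived category of any coherent
sheaf of dg algebras on a projective scheme embeds into the derived category
of a smooth projective scheme. This extends the categorical resolutions of
Kuznetsov--Lunts and Orlov's realizations of finite-dimensional dg algebras. It
answers Orlov's geometricity question for all noncommutative schemes of this kind,
in particular for orders of finite global dimension in every dimension.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction and main results}
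\label{s:intro}

A dg category is called geometric if it is an admissible subcategory of the derived
category of a smooth projective scheme. The notion is due to Orlov \cite{Orlov16},
who proved that it is stable under gluing and asked, in Question~4.4 of
[loc.~cit.], whether all smooth and proper dg categories are geometric.
For a proper dg category which is not smooth, the corresponding problem is to embed
it into a geometric one. Kuznetsov--Lunts \cite{KuznetsovLunts15} constructed
categorical resolutions for all separated schemes of finite type in characteristic
zero, and together with Orlov's gluing theorem, this solves the embedding problem for
proper schemes. On the other hand, Efimov \cite{Efimov20} found a dg algebra with
finite-dimensional total cohomology whose perfect derived category does not embed
into any smooth and proper dg category.

Between these two results lie the noncommutative schemes which are finite over a
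commutative one. Several cases have been treated. Over a point, there are the
finite-dimensional algebras \cite{Auslander71} \cite{Orlov16}, the finite-dimensional
dg algebras \cite{Orlov20} and the proper connective dg algebras
\cite{RaedscheldersStevenson22}. Hereditary orders on curves were compared with
stacks by Chan--Ingalls \cite{ChanIngalls04}, and singular noncommutative curves were
resolved by Burban--Drozd--Gavran \cite{BurbanDrozdGavran17}.
Faber--Ingalls--Okawa--Satriano \cite{FIOS} proved that tame orders of global
dimension two on surfaces are geometric, and \v{S}penko--Van den Bergh
\cite{SpenkoVandenBergh} embedded certain noncommutative resolutions of quotient
varieties into Kirwan resolutions. De~Deyn \cite{DeDeyn} gave a second proof of the
theorem of Kuznetsov--Lunts. We understand that it was designed with a view to
sheaves of algebras, in joint work with Van den Bergh which we have not seen. That
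work may overlap with the special case of our results where the dg algebra is
concentrated in degree zero.

In this article, we solve the embedding problem for all coherent sheaves of dg algebras
on projective schemes. There is no restriction on the dimension, the singularities,
the ramification or the nilpotent ideals, and the dg algebra may have components in
both positive and negative degrees.

To state the results, let $k$ be a field of characteristic zero and $X$ a projective
$k$-scheme. A {\em coherent dg algebra} on $X$ is a sheaf $\ca$ of dg
$\co_X$-algebras such that $\bigoplus_p \ca^p$ is a coherent $\co_X$-module. We write
$\per(\ca)$ for the dg category of perfect right $\ca$-modules. By an {\em orbifold},
we mean a quotient stack $[Y/G]$, where $Y$ is a smooth projective $k$-scheme and $G$
is a finite group, whose action need not be faithful.

\begin{theorem}[Theorem~\ref{thm:main} and Corollary~\ref{cor:resolution}]
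\label{thm:intro}
Let $\ca$ be a coherent dg algebra on $X$. Then $\per(\ca)$ has a categorical
resolution $\per(\ca)\to\ct$, where $\ct$ is geometric and has a semiorthogonal
decomposition into derived categories of orbifolds of dimension at most $\dim X$. In
particular, there is a fully faithful dg functor
\[
\per(\ca) \to \per(W)
\]
for some smooth projective scheme $W$.
\end{theorem}

For $\ca=\co_X$, we recover the embedding of \cite{KuznetsovLunts15} \cite{Orlov16}
for projective schemes, and when $X$ is a point, that of \cite{Orlov20}. By Efimov's
example, the theorem becomes false if one only requires the cohomology of $\ca$ to be
coherent. In the smooth case, we obtain the following answer to Orlov's question.

\begin{theorem}[Corollary~\ref{cor:geometric}]
Each smooth thick subcategory of $\per(\ca)$ is geometric. If $\ca$ is a coherent
$\co_X$-algebra of finite global dimension, then $\cd^b(\coh\ca)$ is geometric.
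\end{theorem}

It also follows that the derived endomorphism algebras of perfect complexes on smooth
projective schemes are exactly the dg algebras $R\Gamma(X,\ca)$
(Corollary~\ref{cor:characterization}), and we obtain an embedding theorem for
quotient stacks with a projective good quotient (Corollary~\ref{cor:stacks}). We make
no claim about smooth and proper dg categories in general.

The proof is by noetherian induction on the dg ideals of $\ca$. Apart from
contractible ideals, which can be discarded, we find a non zero dg ideal of the form
\[
J = Rf_*\sHom(E,F) ,
\]
where $f:\cy\to X$ is a morphism from an orbifold and $E$, $F$ are complexes of
vector bundles on which $\ca$ acts. Then $\per(\ca)$ embeds into a gluing of
$\per(\cy)$ with $\per(\ca/J)$. This step is modeled on the gluing of a blow-up with a
thickening of its center in \cite{KuznetsovLunts15}. For nilpotent $J$, it is a
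version of Auslander's construction \cite{Auslander71}. To continue the induction, one
has to extend the gluing functor from $\per(\ca/J)$ to its resolution. We therefore
prove a stronger statement: the resolution can be chosen so that any given functor
with a coherent kernel extends to it. As in \cite{Orlov20}, the coherence has to hold
at the level of cochains, and we keep track of it using complexes of dg modules.

Here is the plan of the article. In section~\ref{s:kernels}, we recall the results
on geometric categories that we use and set up the kernels. In
section~\ref{s:resolution}, we construct the ideal $J$ and the orbifold $\cy$
(Proposition~\ref{prop:orbifold}) and prove the main theorem. The consequences are
drawn in section~\ref{s:applications}, and section~\ref{s:examples} contains two
examples.

\section{Gluing and kernels}
\label{s:kernels}

\subsection{Geometric categories} \label{ss:geometric}
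From now on, a {\em category} is a small, pretriangulated, idempotent complete dg
category over $k$, and a {\em functor} between such categories is a quasi-functor.
Morphisms of functors are taken in the derived category of bimodules. Fibre products
of objects or functors are homotopy fibre products. We use the following published
results.
\begin{itemize}
\item[(G1)] For each orbifold $\cy$, the category $\per(\cy)$ is geometric. This
holds for all smooth and proper Deligne--Mumford stacks over $k$, by the main theorem
of Bergh--Lunts--Schn\"urer \cite{BerghLuntsSchnuerer16}.
\item[(G2)] A proper category which has a semiorthogonal decomposition with geometric
components is geometric (Theorem~4.15 of \cite{Orlov16}).
\item[(G3)] For orbifolds $W_1$ and $W_2$, Fourier--Mukai transforms yield an
equivalence from $\per(W_1\times W_2)$ to the category of functors
$\per(W_1)\to\per(W_2)$. This follows from \cite{Toen07} \cite{BenZviFrancisNadler10},
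since both categories are smooth and proper.
\item[(G4)] A smooth thick subcategory of a proper category is admissible
\cite{Orlov16}. The components of a semiorthogonal decomposition of a smooth category
are smooth \cite{LuntsSchnuerer14}.
\end{itemize}

For a functor $\gamma:\ct_2\to\ct_1$, the {\em comma category}
$(\ct_1\downarrow\gamma)$ has as objects the triples $t=(t_1,t_2,u)$, where
$t_i\in\ct_i$ and $u:t_1\to\gamma t_2$ is closed of degree $0$. Its morphism complexes
are given by
\begin{equation} \label{eq:comma}
\RHom(t,t')=\RHom(t_1,t'_1)\times_{\RHom(t_1,\gamma t'_2)}\RHom(t_2,t'_2).
\end{equation}
A functor with values in $(\ct_1\downarrow\gamma)$ amounts to functors $\Phi_i$ with
values in $\ct_i$ and a morphism $\Phi_1\to\gamma\Phi_2$. The comma category has a
semiorthogonal decomposition with components $\ct_1$ and $\ct_2$. If these are
geometric, it is proper by (\ref{eq:comma}) and hence geometric by (G2).

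\subsection{Kernels} \label{ss:kernels}
Let $\ca$ be a coherent dg algebra on $X$ and $\co_X(1)$ a very ample line bundle. Let
$\cd(\ca)$ be the derived category of quasi-coherent right dg $\ca$-modules. It is
compactly generated by the twists $\ca(i)$, $i\in\mathbb{Z}$, and $\per(\ca)$ is the
thick subcategory which they generate.

Let $W$ be an orbifold. The quasi-coherent left dg modules over $\ca\boxtimes\co_W$ on
$X\times W$ form an abelian category. They are simply the graded modules over a
coherent graded algebra, obtained by adjoining the differential to
$\ca\boxtimes\co_W$. We call a dg module {\em coherent} if the sum of its components is
a coherent sheaf. A {\em kernel} is an object of the bounded derived category of this
abelian category whose cohomology objects are coherent dg modules. We write
$\ck(\ca,W)$ for the triangulated category of kernels. As usual in a noetherian
situation, each kernel is isomorphic to a bounded complex of coherent dg modules.

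Thus a kernel $M$ is a bicomplex. It has an {\em inner} differential $d$, which is
part of the dg module structure of its terms, and an {\em outer} differential
$\partial$. Only the outer quasi-isomorphisms are inverted. We let $d$ and $\partial$
anticommute and apply the sign rule to the total degree. The total complex $\Tot M$
defines a functor
\[
\Phi_M:\per(\ca)\to\per(W), \quad P\mapsto Rp_{W*}(P\ten^L_\ca\Tot M).
\]
Indeed, the complex $\Phi_M(\ca(i))$ has bounded coherent cohomology and $W$ is smooth.
The assignment $M\mapsto\Phi_M$ is a triangle functor.

For two orbifolds $W_1$ and $W_2$, we define $\ck(W_1,W_2)$ in the same way, using dg
modules over the structure sheaf of $W_1\times W_2$. An object $K$ of $\ck(W_1,W_2)$
gives the Fourier--Mukai transform $\Phi_K$ with kernel $\Tot K$. For
$M\in\ck(\ca,W_1)$, we have the {\em convolution}
\[
M\circ K=Rp_*(M\ten^L_{\co_{W_1}}K)\in\ck(\ca,W_2),
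\]
where $p:X\times W_1\times W_2\to X\times W_2$ is the projection and the functors are
derived in the outer direction. It is a kernel because $W_1$ is smooth and proper.
Convolution is associative, and we have isomorphisms
$\Phi_{M\circ K}\cong\Phi_K\Phi_M$ which are natural in $M$ and $K$.

\begin{lemma} \label{lemma:lifting}
Let $R\in\ck(W_1,W_2)$. Each morphism of functors $\Theta\to\Phi_R$ is isomorphic,
over $\Phi_R$, to the one induced by a morphism $Q\to R$ of $\ck(W_1,W_2)$.
\end{lemma}

\begin{proof}
We may assume that $R$ has coherent terms and lies in the outer degrees $a\le p\le b$.
By (G3), the given morphism comes from a morphism of complexes $q:C\to\Tot R$, where
$C$ is a bounded complex of coherent sheaves. The components $q_p$ of $q$ in the outer
degrees $p$ satisfy $q_p\, d=d\, q_p+\partial\, q_{p-1}$.

Let $S$ be the bicomplex of vector spaces with basis $z_p$, $a\le p\le b$, and $w_p$,
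$a\le p<b$. Here $z_p$ has outer degree $p$ and total degree $0$, and the non zero
differentials are $\partial z_p=w_p=-dz_{p+1}$ for $a\le p<b$. The cohomology of
$\Tot S$ has the class of $z=\sum z_p$ as a basis. We place $C$ in outer degree $0$ and
put $Q=S\ten C$. The formulas
\[
z_p\ten x\mapsto q_p(x), \quad w_p\ten x\mapsto\partial q_p(x)
\]
define a morphism of bicomplexes $Q\to R$. Its composition with the quasi-isomorphism
$C\to\Tot Q$, $x\mapsto z\ten x$, equals $q$.
\end{proof}

\begin{lemma} \label{lemma:comma}
Let $\cb$ be a coherent dg algebra on $X$ and let $\cy$, $W$, $W'$ be orbifolds.
Suppose we are given kernels $E'\in\ck(\cb,\cy)$, $K\in\ck(\cy,W)$, $M'\in\ck(\cb,W)$
and a morphism $u:M'\to E'\circ K$. Let
\[
\Xi=(\Phi_{M'},\Phi_{E'},\Phi_u):\per(\cb)\to\cs=(\per(W)\downarrow\Phi_K)
\]
be the associated functor. Then for each functor $\Theta:\cs\to\per(W')$, there is a
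kernel $N\in\ck(\cb,W')$ such that $\Theta\,\Xi\cong\Phi_N$.
\end{lemma}

\begin{proof}
Each object $(V,U,v)$ of $\cs$ is, functorially, the fibre product of
\[
(V,0,0)\longrightarrow(\Phi_K U,0,0)\longleftarrow(\Phi_K U,U,\mathbf{1}).
\]
Put $\Theta_1(U)=\Theta(\Phi_K U,U,\mathbf{1})$ and $\Theta_2(V)=\Theta(V,0,0)$. We
obtain a morphism $\theta:\Theta_1\to\Theta_2\Phi_K$, and $\Theta\,\Xi$ is the fibre
product of
\[
\Theta_2\Phi_{M'}\longrightarrow\Theta_2\Phi_K\Phi_{E'}
\longleftarrow\Theta_1\Phi_{E'}.
\]
By (G3), we have $\Theta_2\cong\Phi_{Q_2}$ for some $Q_2\in\ck(W,W')$. By
Lemma~\ref{lemma:lifting}, the morphism $\theta$ comes from a morphism
$Q_1\to K\circ Q_2$ of $\ck(\cy,W')$. So we can take for $N$ the shifted cone of the
resulting morphism
\[
(M'\circ Q_2)\oplus(E'\circ Q_1)\to E'\circ K\circ Q_2. \qedhere
\]
\end{proof}

\subsection{Crossed modules} \label{ss:crossed}
Let $J\subset\ca$ be a dg ideal. All our ideals are two-sided and coherent. We need a
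way to produce kernels over $\ca/J$. Let
\[
\tilde{\ca}=\ca\oplus\eps J ,
\]
where $\eps$ is a graded central variable of outer degree $-1$ and inner degree $0$
with $\eps^2=0$, $d\eps=0$ and $\partial\eps=1$. The projection $\tilde{\ca}\to\ca/J$ is
an outer quasi-isomorphism. We define $\ck(\tilde{\ca},W)$ and the convolution as
above, using bicomplexes with an action of $\tilde{\ca}$.

\begin{lemma} \label{lemma:equivalence}
Restriction of scalars is an equivalence $\ck(\ca/J,W)\iso\ck(\tilde{\ca},W)$.
\end{lemma}

\begin{proof}
The usual argument for a quasi-isomorphism of connective dg algebras applies in the
outer direction. Each complex of quasi-coherent sheaves on $X\times W$ is a quotient of
a complex $C$ of sums of vector bundles. Hence each $\tilde{\ca}$-module which is
bounded above has a resolution built from modules $\tilde{\ca}\ten C$, where the $C$ sit
in single outer degrees tending to $-\infty$. These resolutions compute the left adjoint
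$(\ca/J)\ten^L_{\tilde{\ca}}-$ of the restriction. The maps
$\tilde{\ca}\ten C\to(\ca/J)\ten C$ are outer quasi-isomorphisms, so the unit of the
adjunction is invertible. In particular, the left adjoint does not change the outer
cohomology and, after truncation, takes kernels to kernels. Since the restriction
detects isomorphisms, it is an equivalence.
\end{proof}

Restriction of scalars commutes with convolution and with the further restriction to
$\ca$. We will therefore identify $\ck(\ca/J,W)$ with $\ck(\tilde{\ca},W)$ and
$\per(\ca/J)$ with $\per(\Tot\tilde{\ca})$. Let
\[
\beta:\per(\ca)\to\per(\ca/J)
\]
be the extension of scalars. For $M'\in\ck(\ca/J,W)$, the functor $\Phi_{M'}\beta$ is
associated with the restriction of $M'$ to $\ca$.

A {\em crossed module} for $J$ consists of two bounded complexes $N$, $M$ of coherent
left dg $\ca\boxtimes\co_W$-modules and two morphisms of such complexes
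\[
\iota:N\to M, \quad h:J\ten_\ca M\to N
\]
such that
\begin{equation} \label{eq:crossed}
\iota\, h(j\ten m)=jm \quad\mbox{and}\quad h(j\ten\iota n)=jn.
\end{equation}
Here and below, an undecorated tensor product is taken termwise and is not derived. The
cone $\tilde{M}=M\oplus\eps N$ of $\iota$ then becomes an $\tilde{\ca}$-module by
$\eps j\cdot m=\eps h(j\ten m)$ and $\eps j\cdot\eps n=0$. Indeed, the two conditions
(\ref{eq:crossed}) are the Leibniz rule for $\partial$ on these two products. So
$\tilde{M}$ is an object of $\ck(\ca/J,W)$, and the inclusion $M\subset\tilde{M}$ gives a
morphism $\Phi_M\to\Phi_{\tilde{M}}\beta$.

For any $M$, we have the {\em tautological} crossed module, where $N=J\ten_\ca M$, the
map $\iota$ is the multiplication and $h$ is the identity.

\section{Resolution of coherent dg algebras}
\label{s:resolution}

\subsection{Small dg ideals} \label{ss:small}
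Let $\ca$ be a coherent dg algebra on $X$. We say that a graded ideal $J$ is
{\em generically simple} if it is a torsion-free sheaf on an integral closed subscheme
$Z\subset X$ and its stalk $J_\eta$ at the generic point $\eta$ of $Z$ is a simple graded
$\ca_\eta$-bimodule. The differential plays no role in this definition.

\begin{lemma} \label{lemma:dichotomy}
If $\ca\neq 0$, then $\ca$ contains a non zero dg ideal $J$ with one of the following
properties:
\begin{itemize}
\item[a)] for each $W$ and each left dg $\ca\boxtimes\co_W$-module $M$, the dg module
$J\ten_\ca M$ is acyclic;
\item[b)] the ideal $J$ is generically simple.
\end{itemize}
\end{lemma}

\begin{proof}
Choose an associated point $\eta$ of the sheaf $\ca$ whose reduced closure $Z$ is
minimal. The sections of $\ca$ killed by the ideal of $Z$ form a non zero graded ideal,
which is torsion-free on $Z$. Choose a simple graded subbimodule of its stalk at $\eta$.
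Its preimage is a generically simple graded ideal $I$.

By the Leibniz rule, $d$ induces a bimodule morphism $\bar{d}:I\to\ca/I$ of degree $1$.
Its kernel is a dg ideal contained in $I$. If this kernel is non zero, it is
generically simple and we are in case b).

Otherwise, put $J=I+dI$. This is a dg ideal and $\bar{d}:I\to J/I$ is bijective. Let
$C=J\ten_\ca M$ and let $C_1\subset C$ be the image of $I\ten_\ca M$. The composition
\[
I\ten_\ca M\to C\stackrel{d}{\to}C\to C/C_1=(J/I)\ten_\ca M
\]
equals $\bar{d}\ten\mathbf{1}$ and is thus bijective. Hence $d$ is injective on $C_1$ and
$C=C_1\oplus dC_1$. So $C$ is acyclic.
\end{proof}

\subsection{The generic point} \label{ss:generic}
Let $J$ be a generically simple dg ideal, with support $Z$ and generic point $\eta$. We
first describe $J_\eta$ using semilinear representations of a finite group.

\begin{lemma} \label{lemma:generic}
There are a finite extension $L$ of $k(Z)$, a finite group $G$ acting on $L$ over $k(Z)$
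and a finite-dimensional complex $E_L$ of $L$-vector spaces, with a semilinear
$G$-action and a commuting $L$-linear dg action of $\ca_\eta$, such that for
$F_L=J_\eta\ten_{\ca_\eta}E_L$, the map
\[
J_\eta\to\Hom_L(E_L,F_L)^G, \quad j\mapsto(x\mapsto j\ten x)
\]
is an isomorphism of dg bimodules. The ring $\co_{X,\eta}\subset\ca_\eta$ acts on $E_L$
through $k(Z)\subset L$.
\end{lemma}

\begin{proof}
Let $B$ be the quotient of $\ca_\eta$ by the annihilator of the right module $J_\eta$.
It is a finite-dimensional dg algebra over $k(Z)$. Its radical is a graded nilpotent
ideal, so it kills the simple graded bimodule $J_\eta$ and vanishes. The center of $B$
is reduced and therefore lies in degree $0$. A non trivial central idempotent would
decompose $J_\eta$. Thus $B$ is simple.

Let $V$ be a minimal graded left ideal of $B$. We have $V=Be$ for an idempotent $e$ of
degree $0$. The graded division algebra $D=eBe$ is finite-dimensional and hence
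concentrated in degree $0$. We define $d_V(v)=d(v)e$ for $v\in V$. This map satisfies the
Leibniz rule for the action of $B$. It is right $D$-linear, because $e\,d(x)e\in D^1=0$
for $x\in D$. Its square is a $B$-linear endomorphism of degree $2$ and so vanishes. Thus
$V$ is a dg $B$-$D$-bimodule. Since $B=BeB$, Morita theory gives an isomorphism
\begin{equation} \label{eq:morita}
J_\eta\iso\Hom_D(V,J_\eta\ten_B V),
\end{equation}
which is compatible with the differentials and with both actions of $\ca_\eta$.

Let $\kappa$ be the center of $D$ and $n$ the order of the Brauer class of $D^{op}$. By the
Kummer sequence, this class comes from $H^2(\kappa,\mu_n)$, cf.~Chapter~4 of
\cite{GilleSzamuely}. So there are a finite Galois extension $L/\kappa$ containing $\mu_n$ and
a $2$-cocycle of $\Gal(L/\kappa)$ with values in $\mu_n$ whose crossed product
$\bigoplus_\sigma Lu_\sigma$ is a matrix algebra over $D^{op}$. The elements
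$\zeta u_\sigma$, $\zeta\in\mu_n$, form a finite group $G$. It acts on $L$ by conjugation
and spans the crossed product over $L$. A simple left module $U$ over the crossed product
is therefore a semilinear representation of $G$ with $\End_L(U)^G=D$.

Put $E_L=V\ten_D U$. The functor $-\ten_D U$ from finite-dimensional right $D$-modules to
semilinear representations is fully faithful. So the claim follows from
(\ref{eq:morita}).
\end{proof}

\subsection{The orbifold associated with an ideal} \label{ss:orbifold}
We now spread out this description. For a morphism $f:[Y/G]\to X$, the functor $f_*$ is
the direct image from $Y$ followed by the exact functor of $G$-invariants. We use the
same letter $f$ for the product of $f$ with a scheme $W$, and we omit inverse images
from the notation for tensor products. A sheaf on $\cy=[Y/G]$ with an action of $f^*\ca$
is considered as an $\ca\boxtimes\co_\cy$-module supported on the graph of $f$.

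\begin{proposition} \label{prop:orbifold}
Suppose that $\ca$ contains a generically simple dg ideal. Let $W$ be a smooth projective
scheme and $M$ a bounded complex of coherent left dg $\ca\boxtimes\co_W$-modules. Then
there are a non zero dg ideal $J$, an orbifold $\cy$ of dimension at most $\dim X$, a
morphism $f:\cy\to X$ and a crossed module
\[
\iota:F\to E, \quad h:J\ten_\ca E\to F
\]
with the following properties.
\begin{itemize}
\item[a)] Both $E$ and $F$ are left dg $f^*\ca$-modules, placed in outer degree $0$,
which are bounded complexes of vector bundles on $\cy$.
\item[b)] The map $h$ induces an isomorphism $J\iso f_*\sHom(E,F)$, and we have
$R^if_*\sHom(E,F)=0$ for $i>0$.
\item[c)] For each term $M^p$ of $M$, the induced map
\[
J\ten_\ca M^p\to f_*(\sHom(E,F)\ten_\ca M^p)
\]
is invertible, and we have $R^if_*(\sHom(E,F)\ten_\ca M^p)=0$ for $i>0$.
\end{itemize}
\end{proposition}

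\begin{proof}
Let $I$ be a generically simple dg ideal with support $Z$, and let $L$, $G$, $E_L$, $F_L$
be as in Lemma~\ref{lemma:generic}. Let $\iota:F_L=I_\eta\ten_{\ca_\eta}E_L\to E_L$ be the
multiplication. The group $G$ acts on the normalization $Y_0$ of $Z$ in $L$, which is
finite over $Z$.

We view $E_L$ and $F_L$ as constant sheaves on $Y_0$. Each coherent graded subsheaf is
contained in one which is stable under $G$, $d$ and $\ca$: we add its translates under
$G$, then their images under $d$, and then we multiply by $\ca$. So there are coherent
graded subsheaves $F_0\subset F_L$ and $E_0\subset E_L$ of full rank which are stable
under $G$, $d$ and $\ca$ and satisfy $\iota(F_0)\subset E_0$.

A torsion-free sheaf of rank $r$ becomes locally free modulo torsion on the closure of
the generic section of its Grassmannian of quotients of rank $r$. We apply this canonical
modification to the components of $E_0$ and $F_0$, and then a functorial resolution of
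singularities \cite{Kollar07}. We obtain a smooth projective $G$-scheme $Y$, birational
over $Y_0$, on which the subsheaves $E\subset E_L$ and $F\subset F_L$ generated by $E_0$
and $F_0$ are locally free. Let $\cy=[Y/G]$ and let $f:\cy\to X$ be the induced morphism.
Then a) holds.

By Lemma~\ref{lemma:generic}, the sheaf $f_*\sHom(E,F)$ is a coherent dg subbimodule of
full rank of the constant sheaf $I_\eta$ on $Z$. So is $I$. Since $Z$ is projective, there
is an invertible ideal $\mathfrak{c}\subset\co_Z$ with
$\mathfrak{c}\cdot f_*\sHom(E,F)\subset I$. We replace $F$ by $\mathfrak{c}F$. By the
projection formula, we now have $f_*\sHom(E,F)\subset I$.

Next, there is a $G$-stable invertible ideal $\ci\subset\co_Y$ which is ample relative to
$X$. Indeed, let $H$ be an ample line bundle on $Y$. The direct image of $H^{-1}$ in $X$ is
non zero, because $Y\to Z$ is generically finite. So for large $m$, there is a non zero
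map $H\ten\co_X(-m)\to\co_Y$. We let $\ci$ be the product of the translates of its image
under $G$. For $n\ge 0$, put
\[
\ch_n=\sHom(E,\ci^nF) \quad\mbox{and}\quad J_n=f_*\ch_n\subset I.
\]
Each $J_n$ is a non zero dg ideal of $\ca$. The restriction of $\iota$ to $\ci^nF$ and the
evaluation $h:J_n\ten_\ca E\to\ci^nF$ form a crossed module. Indeed, the equalities
(\ref{eq:crossed}) can be checked at the generic point of $Y$, where we have the
tautological crossed module.

It remains to show that b) and c) hold for $J_n$ and $\ci^nF$ when $n$ is large. The higher
direct images vanish by the relative version of Serre's vanishing theorem. For each of
the finitely many terms $M^p$, choose a presentation of the underlying graded module
\[
\ca\ten N_1\to\ca\ten N_0\to M^p\to 0,
\]
where the $N_i$ are graded vector bundles on $X\times W$. It induces an exact sequence
\[
\ch_n\ten N_1\to\ch_n\ten N_0\to\ch_n\ten_\ca M^p\to 0,
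\]
which is the twist by $\ci^n$ of the sequence for $n=0$. By Serre's theorem again, it
stays exact under $f_*$ for large $n$. We have $f_*(\ch_n\ten N_i)=J_n\ten N_i$ by flat base
change and the projection formula. Hence $f_*(\ch_n\ten_\ca M^p)=J_n\ten_\ca M^p$.
\end{proof}

\subsection{The resolution theorem} \label{ss:main}
The ideal of Proposition~\ref{prop:orbifold} depends on $M$, and so does the category
$\ct$ in the following theorem.

\begin{theorem} \label{thm:main}
Let $\ca$ be a coherent dg algebra on $X$, let $W$ be a smooth projective scheme and let
$M\in\ck(\ca,W)$. Then $\Phi_M$ is isomorphic to a composition
\[
\xymatrix{\per(\ca) \ar[r]^-{\Psi} & \ct \ar[r]^-{\rho} & \per(W),}
\]
where $\Psi$ is fully faithful and $\ct$ is a geometric category with a semiorthogonal
decomposition into categories $\per(\cy_i)$ for orbifolds $\cy_i$ of dimension at most
$\dim X$.
\end{theorem}

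\begin{proof}
The claim is clear for $\ca=0$. By noetherian induction, we may assume that it holds for
$\ca/J$, and for all $W$ and all kernels, whenever $J$ is a non zero dg ideal. We
represent $M$ by a bounded complex of coherent dg modules.

Suppose first that $\ca$ contains an ideal $J$ as in part a) of
Lemma~\ref{lemma:dichotomy}. Then $J$ is acyclic, so $\beta$ is an equivalence. Let
$\tilde{M}\in\ck(\ca/J,W)$ be the cone of the tautological crossed module. The terms of
$J\ten_\ca M$ are acyclic, so the morphism $\Phi_M\to\Phi_{\tilde{M}}\beta$ is invertible.
The claim follows from the induction hypothesis for $\tilde{M}$.

Otherwise, by Lemma~\ref{lemma:dichotomy}, we can apply Proposition~\ref{prop:orbifold}.
Let $J$, $f:\cy\to X$ and $F\to E$ be the data which it provides. We have two kernels over
$\ca/J$, namely
\[
\tilde{E}=E\oplus\eps F\in\ck(\ca/J,\cy) \quad\mbox{and}\quad
\tilde{M}=M\oplus\eps(J\ten_\ca M)\in\ck(\ca/J,W).
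\]

{\em Step 1: Comparison of the two kernels.} Put
\[
K=E^\vee\ten_\ca M\in\ck(\cy,W).
\]
Since $E$ and $F$ are flat over $\cy$, we have
\[
E\circ K=Rf_*(\sHom(E,E)\ten_\ca M), \quad F\circ K=Rf_*(\sHom(E,F)\ten_\ca M).
\]
We compute $Rf_*$ using the \v{C}ech complex of a finite cover of $Y$ by $G$-stable affine
open subsets. The maps $m\mapsto\mathbf{1}_E\ten m$ and
$j\ten m\mapsto h(j\ten -)\ten m$ are $\ca$-linear and commute with the structure maps
$\iota$ and $h$. So they define an $\tilde{\ca}$-linear map $u$ and a commutative square
\begin{equation} \label{eq:square-M}
\vcenter{\xymatrix{
M \ar[r] \ar[d] & E\circ K \ar[d] \\
\tilde{M} \ar[r]^-u & \tilde{E}\circ K .
}}
\end{equation}
The vertical maps are injective. Up to a shift, the map induced on their cokernels is
$J\ten_\ca M\to F\circ K$. It is an outer quasi-isomorphism by part c) of
Proposition~\ref{prop:orbifold}. Thus the square is homotopy cartesian.

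{\em Step 2: Use of the induction hypothesis.} The morphism $u$ defines a functor
\[
\Xi=(\Phi_{\tilde{M}},\Phi_{\tilde{E}},\Phi_u):
\per(\ca/J)\to\cs=(\per(W)\downarrow\Phi_K).
\]
The category $\cs$ is geometric by section~\ref{ss:geometric}. So there are a smooth
projective scheme $W'$ and a fully faithful functor $\Theta:\cs\to\per(W')$ which has a
left adjoint $\Theta^*$. By Lemma~\ref{lemma:comma}, the functor $\Theta\,\Xi$ is associated
with a kernel in $\ck(\ca/J,W')$. The induction hypothesis gives a factorization
$\Theta\,\Xi\cong\rho'\Psi'$ through a fully faithful functor $\Psi':\per(\ca/J)\to\ct'$, with
$\ct'$ as in the statement. Then we have $\Theta^*\rho'\Psi'\cong\Xi$. The components of
$\Theta^*\rho'$ are two functors and a morphism
\[
\phi:\ct'\to\per(W), \quad \gamma:\ct'\to\per(\cy), \quad \hat{u}:\phi\to\Phi_K\gamma ,
\]
and the restriction of this triple along $\Psi'$ is isomorphic to
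$(\Phi_{\tilde{M}},\Phi_{\tilde{E}},\Phi_u)$.

{\em Step 3: The embedding.} Put $\ct=(\per(\cy)\downarrow\gamma)$. This category is
geometric and has a semiorthogonal decomposition of the required form. The inclusion
$E\subset\tilde{E}$ gives a morphism
$v:\Phi_E\to\Phi_{\tilde{E}}\beta\cong\gamma\Psi'\beta$ and hence a functor
\[
\Psi=(\Phi_E,\Psi'\beta,v):\per(\ca)\to\ct.
\]
To see that $\Psi$ is fully faithful, it suffices to consider morphisms from $P=\ca(i)$ to
$P'=\ca(i')$. We use formula (\ref{eq:comma}) and the full faithfulness of $\Psi'$. What we
have to show is that the square
\[
\xymatrix{
\RHom(P,P') \ar[r] \ar[d] & \RHom(\Phi_EP,\Phi_EP') \ar[d] \\
\RHom(\beta P,\beta P') \ar[r] & \RHom(\Phi_EP,\Phi_{\tilde{E}}\beta P')
}
\]
is homotopy cartesian. This square is obtained by totalizing, twisting by $i'-i$ and
applying $R\Gamma(X,-)$ to the square
\[
\xymatrix{
\ca \ar[r] \ar[d] & Rf_*\sHom(E,E) \ar[d] \\
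\tilde{\ca} \ar[r] & Rf_*\sHom(E,\tilde{E}) ,
}
\]
whose horizontal maps are given by the actions. Up to a shift, the map induced on the
cokernels of the vertical maps is $J\to Rf_*\sHom(E,F)$. It is a quasi-isomorphism by
part b) of Proposition~\ref{prop:orbifold}. So $\Psi$ is fully faithful.

{\em Step 4: The extension.} Define $\rho:\ct\to\per(W)$ by
\[
\rho(U,t,U\to\gamma t)=\phi(t)\times_{\Phi_K\gamma(t)}\Phi_K(U),
\]
where the first structure map is $\hat{u}$. By Step~2, the functor $\rho\Psi$ is the fibre
product of
\[
\Phi_{\tilde{M}}\beta\longrightarrow\Phi_{\tilde{E}\circ K}\beta
\longleftarrow\Phi_{E\circ K}.
\]
Since the square (\ref{eq:square-M}) is homotopy cartesian, this fibre product is
$\Phi_M$.
\end{proof}

\section{Geometric noncommutative schemes}
\label{s:applications}

\subsection{Categorical resolutions} \label{ss:resolutions}
A fully faithful functor $\Psi:\per(\ca)\to\ct$ extends to a fully faithful functor
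$\pi^*:\cd(\ca)\to\cd(\ct)$ between the unbounded derived categories. This functor has a
right adjoint $\pi_*$, and both commute with arbitrary sums. Following
\cite{KuznetsovLunts15}, we call $\Psi$ a {\em categorical resolution} if $\ct$ is smooth
and $\pi_*$ takes the objects of $\ct$ to dg modules with bounded coherent cohomology.

\begin{corollary} \label{cor:resolution}
The functor $\Psi$ of Theorem~\ref{thm:main} is a categorical resolution.
\end{corollary}

\begin{proof}
The category $\ct$ is smooth and proper, since it is geometric. For $t\in\ct$ and
$i\in\mathbb{Z}$, the complex
\[
R\Gamma(X,(\pi_*t)(i))=\RHom(\Psi(\ca(-i)),t)
\]
therefore has finite-dimensional total cohomology. Embed $X$ into a projective space using
$\co_X(1)$. Beilinson's resolution of the diagonal shows that the direct image of $\pi_*t$
is perfect. Hence $\pi_*t$ has bounded coherent cohomology.
\end{proof}

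Theorem~\ref{thm:intro} follows by taking $M=0$.

\subsection{Orlov's question} \label{ss:orlov}
We say that a coherent $\co_X$-algebra has finite global dimension if this holds for its
algebras of sections over the affine open subsets of $X$.

\begin{corollary} \label{cor:geometric}
\begin{itemize}
\item[a)] If $\ca$ is a coherent dg algebra on $X$, then each smooth thick subcategory of
$\per(\ca)$ is geometric.
\item[b)] If $\ca$ is a coherent $\co_X$-algebra of finite global dimension, then
$\cd^b(\coh\ca)$ is geometric.
\end{itemize}
\end{corollary}

\begin{proof}
a) By Theorem~\ref{thm:intro}, the subcategory embeds into $\per(W)$ for a smooth
projective scheme $W$. Its image is admissible by (G4).

b) Each bounded complex of coherent $\ca$-modules is locally perfect and hence compact in
$\cd(\ca)$. So we have $\cd^b(\coh\ca)=\per(\ca)$. By Corollary~\ref{cor:resolution}, the
functor $\pi_*$ induces a right adjoint of $\Psi$. Thus $\per(\ca)$ is a component of a
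semiorthogonal decomposition of $\ct$. It is smooth by (G4), and part a) applies.
\end{proof}

\begin{corollary} \label{cor:characterization}
For a dg $k$-algebra $\Lambda$, the following are equivalent:
\begin{itemize}
\item[i)] $\Lambda$ is quasi-isomorphic to $\RHom(P,P)$ for a perfect complex $P$ on a
smooth projective scheme;
\item[ii)] $\Lambda$ is quasi-isomorphic to $R\Gamma(X,\ca)$ for a coherent dg algebra $\ca$
on a projective scheme $X$.
\end{itemize}
\end{corollary}

\begin{proof}
If i) holds, represent $P$ by a bounded complex of vector bundles and take
$\ca=\sHom(P,P)$. If ii) holds, let $P$ be the image of the free module $\ca$ under the
embedding of Theorem~\ref{thm:intro}.
\end{proof}

\subsection{Quotient stacks} \label{ss:stacks}
Let $H$ be a reductive group acting on a $k$-scheme $S$ of finite type. Assume that there
is a good quotient $q:S\to X$ with $X$ projective. For example, $S$ may be the semistable
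locus of a linearized action on a projective scheme. We allow $S$ to be singular and the
stabilizers to have positive dimension.

\begin{corollary} \label{cor:stacks}
Let $V$ be a bounded complex of $H$-equivariant vector bundles on $S$. The thick
subcategory of $\per([S/H])$ generated by $V$ embeds into $\per(W)$ for a smooth
projective scheme $W$. If it is smooth, it is geometric.
\end{corollary}

\begin{proof}
The functor $q_*(-)^H$ is exact and preserves coherence. So $\ca=q_*\sHom(V,V)^H$ is a
coherent dg algebra on $X$, and we have $\RHom(V,V)=R\Gamma(X,\ca)$. We conclude by
Corollary~\ref{cor:characterization} and (G4).
\end{proof}

\section{Two examples}
\label{s:examples}

In both examples, we take $M=0$.

\subsection{An order on a surface}
Let $X$ be a smooth connected projective surface and $\mathfrak{m}$ the ideal of a rational
point. Consider the order
\[
\ca=\begin{pmatrix}\co_X&\mathfrak{m}\\ \co_X&\co_X\end{pmatrix}.
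\]
Let $f:Y\to X$ be the blow-up of the point and $C$ its exceptional curve. The order acts on
the bundle $E=\co_Y\oplus\co_Y$ of column vectors and preserves the subsheaf
$F=\co_Y(-C)\oplus\co_Y$. We have
\[
J=Rf_*\sHom(E,F)=\begin{pmatrix}\mathfrak{m}&\mathfrak{m}\\ \co_X&\co_X\end{pmatrix}
\quad\mbox{and}\quad \ca/J=k.
\]
The kernel $\tilde{E}$ is $E/F=\co_C$. So $\per(\ca)$ embeds into the category of triples
$(U,t,U\to t\ten\co_C)$, where $U\in\per(Y)$ and $t\in\per(k)$.

\subsection{A square-zero extension}
Let $X$ be smooth, projective and connected, let $N$ be a line bundle on $X$ and let $r$ be
any integer. Consider the trivial extension $\ca=\co_X\oplus N[-r]$, which is not connective
if $r>0$. We can take
\[
\cy=X, \quad E=\co_X, \quad F=J=N[-r], \quad \iota=0.
\]
Then $\ca/J=\co_X$ needs no further resolution, and $\Tot\tilde{E}=\co_X\oplus N[1-r]$. So
$\per(\ca)$ embeds into the gluing of two copies of $\per(X)$ along the tensor product with
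this complex. If $X=\operatorname{Spec}k$ and $r=0$, this gluing is the derived category of
the Auslander algebra of the dual numbers.

\begin{thebibliography}{99}

\bibitem{Auslander71}
Maurice Auslander, \emph{Representation dimension of Artin algebras}, Queen Mary College
Mathematics Notes, London, 1971.

\bibitem{BenZviFrancisNadler10}
David Ben-Zvi, John Francis, and David Nadler, \emph{Integral transforms and Drinfeld
centers in derived algebraic geometry}, J. Amer. Math. Soc. \textbf{23} (2010), 909--966.

\bibitem{BerghLuntsSchnuerer16}
Daniel Bergh, Valery~A. Lunts, and Olaf~M. Schn\"urer, \emph{Geometricity for derived
categories of algebraic stacks}, Selecta Math. (N.S.) \textbf{22} (2016), 2535--2568.

\bibitem{BurbanDrozdGavran17}
Igor Burban, Yuriy Drozd, and Volodymyr Gavran, \emph{Minors and resolutions of
non-commutative schemes}, Eur. J. Math. \textbf{3} (2017), 311--341.

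\bibitem{ChanIngalls04}
Daniel Chan and Colin Ingalls, \emph{Non-commutative coordinate rings and stacks}, Proc.
London Math. Soc. (3) \textbf{88} (2004), 63--88.

\bibitem{DeDeyn}
Timothy De~Deyn, \emph{Categorical resolutions of filtered schemes}, preprint, 2023.

\bibitem{Efimov20}
Alexander~I. Efimov, \emph{Categorical smooth compactifications and generalized
Hodge-to-de Rham degeneration}, Invent. Math. \textbf{222} (2020), 667--694.

\bibitem{FIOS}
Eleonore Faber, Colin Ingalls, Shinnosuke Okawa, and Matthew Satriano, \emph{On stacky
surfaces and noncommutative surfaces}, preprint, 2022.

\bibitem{GilleSzamuely}
Philippe Gille and Tam\'as Szamuely, \emph{Central simple algebras and Galois cohomology},
Cambridge Univ. Press, Cambridge, 2006.

\bibitem{Kollar07}
J\'anos Koll\'ar, \emph{Lectures on resolution of singularities}, Annals of Mathematics
Studies, vol. 166, Princeton Univ. Press, Princeton, 2007.

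\bibitem{KuznetsovLunts15}
Alexander Kuznetsov and Valery~A. Lunts, \emph{Categorical resolutions of irrational
singularities}, Int. Math. Res. Not. (2015), no.~13, 4536--4625.

\bibitem{LuntsSchnuerer14}
Valery~A. Lunts and Olaf~M. Schn\"urer, \emph{Smoothness of equivariant derived
categories}, Proc. London Math. Soc. (3) \textbf{108} (2014), 1226--1276.

\bibitem{Orlov16}
Dmitri Orlov, \emph{Smooth and proper noncommutative schemes and gluing of DG categories},
Adv. Math. \textbf{302} (2016), 59--105.

\bibitem{Orlov20}
\bysame, \emph{Finite-dimensional differential graded algebras and their geometric
realizations}, Adv. Math. \textbf{366} (2020), 107096.

\bibitem{RaedscheldersStevenson22}
Theo Raedschelders and Greg Stevenson, \emph{Proper connective differential graded algebras
and their geometric realizations}, Eur. J. Math. \textbf{8} (2022).

\bibitem{SpenkoVandenBergh}
\v{S}pela \v{S}penko and Michel Van~den Bergh, \emph{Comparing the Kirwan and
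noncommutative resolutions of quotient varieties}, J. Reine Angew. Math. \textbf{801}
(2023).

\bibitem{Toen07}
Bertrand To\"en, \emph{The homotopy theory of dg-categories and derived Morita theory},
Invent. Math. \textbf{167} (2007), 615--667.

\end{thebibliography}

\end{document}
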